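\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newcommand{\PQE}{\mathrm{PQE}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\sP}{\#\mathrm{P}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\mn}[1]{\mathsf{#1}}

\begin{document}

\title{Rewritability and a Counting Dichotomy\\ for All Homomorphism-Closed Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the data complexity of counting the subinstances that satisfy a
query, for all queries that are preserved under homomorphisms and for schemas
of any arity. This covers unions of conjunctive queries (UCQs), disjunctive
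Datalog, the complements of MMSNP sentences, and ontology-mediated queries.
The problem is always in $\FP$ or $\sP$-hard, and it is $\sP$-hard whenever the
query is not FO-rewritable. The same holds for query evaluation on
tuple-independent databases, both with unrestricted probabilities and with
probabilities from any fixed nonempty set of rationals strictly between $0$
and $1$. As soon as two such probabilities are available, the polynomial case
consists of the safe UCQs of Dalvi and Suciu. With a single probability this is
no longer so: we exhibit an unsafe UCQ whose satisfying subinstances can be
counted in polynomial time.
\end{abstract}

\section{Introduction}

An ontology-mediated query (OMQ) combines a database query with an ontology,
and the usual way to execute it is to rewrite it into a language that database
systems support. Feier, Kuusisto, and Lutz \cite{FKL} showed how to decide
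whether a rewriting into first-order logic (FO) exists, for monadic disjunctive
Datalog (MDDLog), for MMSNP, and for OMQs based on expressive description
logics. Their work is part of a programme that seeks to determine the data
complexity of each individual query and to explain it in terms of rewritability
\cite{BCLW}. On ordinary data, many queries without an FO-rewriting are still
tractable. The situation is different when the facts are uncertain. In a
tuple-independent database, each fact is present with a given probability, and
\emph{probabilistic query evaluation} (PQE) asks for the probability that the
query is true. When all probabilities are $1/2$, this amounts to counting the
subinstances that satisfy the query, a problem also known as uniform
reliability or model counting.

Two lines of work have studied these problems query by query. The first
concerns unions of conjunctive queries (UCQs). Dalvi and Suciu \cite{DS} proved
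that PQE is in polynomial time for a decidable class of \emph{safe} UCQs and
$\sP$-hard for all others, and Kenig and Suciu \cite{KS} showed that the
probabilities $1/2$ and $1$ suffice for hardness. For subinstance counting,
Amarilli and Kimelfeld \cite{AK} obtained a dichotomy for conjunctive queries
without self-joins, and \cite{KS} proves hardness for a special class of
unsafe UCQs. Both papers leave the case of general UCQs open. The second line
concerns queries that are not FO-rewritable. Jung and Lutz \cite{JL} proved
that PQE is $\sP$-hard for such queries in a class of OMQs based on
$\mathcal{ELI}$. Amarilli and Ceylan \cite{AC} extended this to all
homomorphism-closed queries over schemas of arity two, and Amarilli \cite{Am}
strengthened their result to subinstance counting. Schemas of higher arity are
left open there, even for PQE with unrestricted probabilities.

This paper settles both questions. Let $Q$ be any homomorphism-closed query
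over any schema, and let $P$ be any nonempty set of rationals strictly between
$0$ and $1$. We show that PQE for $Q$ with probabilities from $P$ is in
polynomial time or $\sP$-hard (Theorem~\ref{thm:main}). It is $\sP$-hard unless
$Q$ is rewritable into a union of hierarchical conjunctive queries. If $P$ has
at least two elements, or if probabilities are unrestricted, the dividing line
is rewritability into a safe UCQ. One might expect the same for $P=\{1/2\}$,
but we give an unsafe UCQ for which subinstance counting is in polynomial time
(Proposition~\ref{prop:example}). The dichotomy for counting thus has tractable
cases of its own. Our proof does not use the earlier dichotomies, except to
identify the polynomial case with the safe UCQs.

Our main tool is to cut an instance along two \emph{sets} of constants, and to
use these sets as the left and right nodes of a bipartite graph. This makes the
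arity of the schema irrelevant. If cutting can make $Q$ false, we prove
hardness. Otherwise, repeated cutting produces an FO-rewriting. The cutting
operation generalizes the dissociation of edges from \cite{AC}. From that paper
we also take the choice of a cut of minimum weight and the case distinction on
iterated gadgets. Replicating facts until they are almost surely present is in
the spirit of the saturation technique of \cite{Am}. For rewritable queries, we
use an inclusion--exclusion step as in \cite{DS}, and then replace the syntactic
test for safety by a numerical one: facts without a common constant must not
influence each other. If the test succeeds, probabilities can be computed as
telescoping products. If it fails, we extract a $2\times2$ matrix of rank two,
the familiar source of hardness for partition functions \cite{DG,BG}.

The paper is organized as follows. Section~\ref{sec:prelim} fixes notation.
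Section~\ref{sec:splits} introduces splits and relates them to
FO-rewritability, and Section~\ref{sec:spin} provides a hardness lemma that is
used twice. Section~\ref{sec:tight} deals with queries that have a tight split
and Section~\ref{sec:bounded} with the remaining ones. We assemble the
dichotomy in Section~\ref{sec:dicho}, apply it to OMQs in
Section~\ref{sec:omq}, and conclude in Section~\ref{sec:disc}.

\section{Preliminaries}
\label{sec:prelim}

We fix a finite relational schema and a countably infinite set of constants. An
\emph{instance} is a finite set of facts. Our inductions need queries that may
refer to some constants, so let $K$ be a finite set of constants. The constants
outside $K$ are \emph{free}. We write $\fr(f)$ for the set of free constants in
the fact $f$, and call $f$ \emph{ground} if $\fr(f)=\emptyset$. A
\emph{$K$-homomorphism} from $I$ to $J$ is a map on constants that fixes every
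element of $K$, sends free constants to free constants, and sends the facts of
$I$ to facts of $J$. We write $I\to_K J$ if there is one. The \emph{$K$-sum}
$I\oplus_K J$ is the union of $I$ and $J$ after renaming their free constants
apart.

A \emph{$K$-query} is a Boolean query $Q$ such that $I\models Q$ and $I\to_K J$
imply $J\models Q$. The $\emptyset$-queries are the \emph{homomorphism-closed}
queries. Every $K$-query is also a $K'$-query for all finite $K'\supseteq K$. A
$K$-query $Q$ is \emph{bounded} if there is a finite set of instances, its
\emph{patterns}, such that $I\models Q$ iff $M\to_K I$ for some pattern $M$. For
$K=\emptyset$, this says that $Q$ is equivalent to a UCQ, and by Rossman's
theorem \cite{Ro} this holds iff $Q$ is FO-rewritable.

A \emph{tuple-independent database} (TID) is an instance $I$ with a rational
probability in $(0,1]$ for each fact. Its random \emph{world} $W\subseteq I$
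contains each fact independently with the given probability. Subsets of $I$ are
TIDs with the inherited probabilities. We put
\[
 \chi_Q(I)=\begin{cases}0&\text{if } I\models Q,\\ 1&\text{otherwise,}\end{cases}
 \qquad\qquad Z_Q(I)=\mathbb{E}[\chi_Q(W)].
\]
The problem $\PQE(Q)$ is to compute $1-Z_Q(I)$ from $I$, and $\PQE_P(Q)$ is its
restriction to TIDs with probabilities in $P$. Thus $\PQE_{\{1/2\}}(Q)$ is
subinstance counting, up to the factor $2^{|I|}$.

From now on, $P$ is a fixed nonempty set of rationals in $(0,1)$, and $p$ is a
fixed element of $P$. All reductions are polynomial time Turing reductions. We
call $Q$ \emph{hard} if $\PQE_P(Q)$ is $\sP$-hard. Our source of hardness is
the theorem of Provan and Ball \cite{PB} that counting the independent sets of
a bipartite graph is $\sP$-hard. Graphs are finite and simple, and bipartite
graphs come with a left and a right side.

Although probability $1$ is not available, a fixed number of facts can be made
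certain. For a $K$-query $Q$ and an instance $D$, let $Q^D$ be the $K$-query
with $I\models Q^D$ iff $I\oplus_K D\models Q$.

\begin{lem}
\label{lem:background}
$\PQE_P(Q^D)$ reduces to $\PQE_P(Q)$.
\end{lem}
\begin{proof}
Rename the free constants of $D$ apart from those of the input $I$, and remove
from $I$ the ground facts that are in $D$. Then $Z_Q(I\cup D)$ is a multilinear
function of the probabilities of the facts in $D$. The oracle gives its values
on $\{0,p\}^D$, and these determine its value at $(1,\dots,1)$.
\end{proof}

\section{Splits and FO-Rewritability}
\label{sec:splits}

A \emph{split} of an instance $M$ is a pair $(X,Y)$ of disjoint finite sets of
free constants. A fact of $M$ is \emph{mixed} if it contains constants from
both $X$ and $Y$, \emph{left} if it contains constants from $X$ but not from
$Y$, \emph{right} in the symmetric case, and \emph{neutral} otherwise. Let $X'$
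and $Y'$ be fresh copies of $X$ and $Y$. The \emph{dissociation} of $M$ is
obtained by replacing each mixed fact with two facts, one in which $Y$ is
renamed to $Y'$ and one in which $X$ is renamed to $X'$. It has a
$K$-homomorphism to $M$. The split is \emph{tight} for $Q$ if $M$ satisfies $Q$
and the dissociation does not. We say that $Q$ \emph{has a tight split} if this
happens for some $M$, $X$, and $Y$.

\begin{exa}
Let $M=\{\mn A(a),\mn B(b),\mn C(c),\mn S(a,b,c)\}$, $X=\{a\}$, and
$Y=\{b,c\}$. The dissociation is the sum of $\{\mn A(a),\mn S(a,b',c')\}$ and
$\{\mn B(b),\mn C(c),\mn S(a',b,c)\}$. Both summands are copies of proper
subsets of $M$. With $Y=\{b\}$, the result would still be connected through
$c$, and it would have more facts than $M$.
\end{exa}

The progress made in this example is what drives the next proof.

\begin{lem}
\label{lem:bounded}
Every $K$-query without a tight split is bounded.
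\end{lem}
\begin{proof}
Call an instance \emph{$0$-shallow over $K'$} if all its constants are in $K'$.
For $r>0$, call it \emph{$r$-shallow over $K'$} if it is a $K'$-sum of
instances, each of which is $(r-1)$-shallow over $K'\cup S$ for some set $S$ of
at most $r$ constants. Up to $K'$-homomorphic equivalence, there are only
finitely many $r$-shallow instances over $K'$. This follows by induction on
$r$, since the sets $S$ can be renamed and equivalent summands can be merged.
Let $Q$ be a $K$-query without a tight split.

\smallskip\noindent
\textbf{Claim.} Let $K'\supseteq K$, let every fact of $N$ have at most $r$
constants outside $K'$, and let $D\oplus_{K'}N\models Q$. Then there is an
$N'\to_{K'}N$ that is $r$-shallow over $K'$ and satisfies
$D\oplus_{K'}N'\models Q$.
\smallskip

We use induction on $r$, the case $r=0$ being trivial. In the inductive step,
`free' and `ground' refer to $K'$. Write $N$ as the sum of its ground facts and
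one further summand. Suppose that a summand $N_0$ without ground facts contains
facts $f,g$ with $\fr(f)\cap\fr(g)=\emptyset$. Let $X=\fr(f)$, and let $Y$
consist of the other free constants of $N_0$. Dissociation preserves $Q$. It
replaces $N_0$ by two summands, namely copies of $N_0$ without its right facts
and of $N_0$ without its left facts. Both have fewer facts than $N_0$, because
$g$ is right and $f$ is left. Hence we can repeat this step only finitely
often.

In the end, any two facts in a non-ground summand $N_0$ share a free constant.
Let $S=\fr(f)$ for some $f\in N_0$. Every fact of $N_0$ has at most $r-1$
constants outside $K'\cup S$. Apply the induction hypothesis to $N_0$ and
$K'\cup S$, with the other summands added to $D$. Doing so for one summand
after the other proves the claim.

Now take $K'=K$, $D=\emptyset$, and $r$ the maximum arity. Every instance that
satisfies $Q$ receives a $K$-homomorphism from an $r$-shallow one that
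satisfies $Q$, and finitely many of the latter suffice as patterns.
\end{proof}

The rewritings also have a restricted shape. A conjunctive query (CQ) is
\emph{hierarchical} if for any two variables, the sets of atoms that contain
them are disjoint or one is included in the other.

\begin{lem}
\label{lem:hier}
Every homomorphism-closed query without a tight split is equivalent to a finite
union of hierarchical CQs.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:bounded}, the query has finitely many patterns. We may assume
that they are cores and that none maps to another. Suppose that $x,y$ witness
that a pattern $M$ is not hierarchical. Let $M'$ be the dissociation for
$(\{x\},\{y\})$ and $g\colon M'\to M$ the map that undoes the renaming. Some
pattern maps to $M'$ and thus to $M$, so this pattern is $M$. As $M$ is a core,
there is a homomorphism $h\colon M\to M'$ such that $g\circ h$ is the identity.
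A left fact is its own unique preimage under $g$, and a left fact exists, so
$h(x)=x$. Likewise, $h(y)=y$. But $M$ has a fact that contains both $x$ and
$y$, while $M'$ has none.
\end{proof}

Splits also give us instances for reductions. Let $L$, $R$, and $C$ be finite
sets of left, right, and mixed facts whose free constants all lie in $X\cup Y$.
A \emph{labeled graph} is a bipartite graph whose left nodes, right nodes, and
edges are labeled with subsets of $L$, $R$, and $C$, respectively. An edge is
\emph{full} if its label is $C$, and a node is \emph{bare} if its label is
empty. We identify a labeled graph with the following instance. Take a private
copy $X_u$ of $X$ for each left node $u$ and a private copy $Y_v$ of $Y$ for
each right node $v$. Then include the facts in the labels of $u$, $v$, and $uv$,
with $X$ renamed to $X_u$ and $Y$ to $Y_v$. We use three observations freely.
\begin{itemize}
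\item Different nodes and edges contribute disjoint sets of facts. The
subinstances of a labeled graph are thus obtained by shrinking its labels.
\item A side-preserving graph homomorphism under which labels can only grow
induces a $K$-homomorphism.
\item The mixed facts of the split $(X_u,Y_v)$ are the facts of the edge $uv$.
Dissociation replaces this edge by two edges with the same label, which join
$u$ and $v$ to new bare leaves.
\end{itemize}

\section{Spin Systems}
\label{sec:spin}

The systems that arise below have node weights of both signs, and we need
hardness on simple graphs. We therefore give a direct proof by interpolation.

A \emph{spin system} consists of finite sets $\Sigma,\Sigma'$ of \emph{spins},
nonzero rational weights $\mu$ on $\Sigma$ and $\nu$ on $\Sigma'$, a nonnegative
rational matrix $H$ on $\Sigma\times\Sigma'$, and finite sets $\Phi,\Phi'$ of
positive rational functions on $\Sigma,\Sigma'$, called \emph{fields}. An input
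is a bipartite graph in which every left node has a list of fields from $\Phi$
and every right node a list from $\Phi'$. An assignment of spins $a_u\in\Sigma$
to the left nodes and $b_v\in\Sigma'$ to the right nodes has the weight
\[
 \prod_u\mu(a_u)\prod_v\nu(b_v)\prod_{uv}H(a_u,b_v),
\]
multiplied by the values of all listed fields at the assigned spins. The
\emph{partition function} is the sum of these weights.

The \emph{point} of a spin $a\in\Sigma$ is $(\log\varphi(a))_{\varphi\in\Phi}$.
A pair $a_0,a_1$ is \emph{exposed} if its points are distinct and the segment
between them is a face of the convex hull of all points that contains the point
of no other spin. The same notions apply to $\Sigma'$.

\begin{lem}
\label{lem:spin}
Let $a_0,a_1$ and $b_0,b_1$ be exposed pairs and $H_{ij}=H(a_i,b_j)$. If
$H_{00},H_{01},H_{10}>0$ and $H_{00}H_{11}\neq H_{01}H_{10}$, then computing
the partition function is $\sP$-hard.
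\end{lem}
\begin{proof}
Let $\theta=H_{00}H_{11}/(H_{01}H_{10})$, so that $\theta\ge0$ and
$\theta\neq1$. For sets $A$ of left nodes and $B$ of right nodes of a graph
$G$, let $e(A,B)$ be the number of edges between them. We extend functions on
nodes to sets by summation. We first show how to compute, from $G$ and a
function $d$ from nodes to natural numbers written in unary, all numbers
\[
 N_{ij}(G,d)=\sum_{A,B\colon d(A)=i,\ d(B)=j}\theta^{e(A,B)}
 \qquad(\text{with }0^0=1).
\]

Let $w=1+\ell\cdot\deg+\,\ell^2\cdot d$, where $\ell$ exceeds the numbers of
nodes and of edges. For each field $\varphi$, choose a number $k_\varphi$, and
give each node $x$ on the side of $\varphi$ exactly $k_\varphi w(x)$ copies of
$\varphi$. This multiplies the weight of an assignment by
$\prod_\varphi y_\varphi^{k_\varphi}$, where
$y_\varphi=\prod_u\varphi(a_u)^{w(u)}$ for left fields, and similarly for right
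fields. The vector $y$ depends only on the total $w$-weight that each spin
receives, so we can list its polynomially many possible values. There are
constantly many fields. By varying the $k_\varphi$ and solving Vandermonde
systems, one variable after the other, we obtain for each $y$ the total weight
of the assignments with that vector.

Up to a known factor, $(\log y_\varphi)_{\varphi\in\Phi}$ is a convex
combination of the points of the spins $a_u$ with positive coefficients. As
$a_0,a_1$ is exposed, $y$ reveals whether only these two spins are used on the
left. If so, it also reveals $w(A)$, where $A$ is the set of nodes with spin
$a_1$. The same holds on the right, with $B$ the set of nodes with spin $b_1$.
Without fields, such an assignment has weight $\theta^{e(A,B)}$ times a nonzero
number that depends only on $|A|$, $|B|$, $\deg(A)$, and $\deg(B)$. These four
numbers, as well as $d(A)$ and $d(B)$, can be read off from $w(A)$ and $w(B)$.
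This yields the $N_{ij}(G,d)$.

Now let $G$ have $m$ edges, and obtain $G_k$ by replacing each edge with $k$
parallel paths of length three. Let $d$ be the degree in $G$ on the old nodes
and $0$ on the new ones. The matrix
$T=\left(\begin{smallmatrix}1&1\\1&\theta\end{smallmatrix}\right)^3$ is
positive and nonsingular, so $\xi=T_{00}T_{11}/(T_{01}T_{10})$ is positive and
different from $1$. Summing over the new nodes gives
\[
 N_{ij}(G_k,d)=T_{00}^{k(m-i-j)}\,T_{10}^{ki}\,T_{01}^{kj}
 \sum_{A,B\colon d(A)=i,\ d(B)=j}\xi^{k\,e(A,B)},
\]
where $A,B$ now range over sets of nodes of $G$. We can thus compute
$\sum_{A,B}\xi^{k\,e(A,B)}$ for $k=1,\dots,m+1$. One more Vandermonde system
gives the number of pairs with $e(A,B)=0$, which is the number of independent
sets of $G$.
\end{proof}

\section{Hardness of Queries with a Tight Split}
\label{sec:tight}

This section proves the following, using only the probability $p$.

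\begin{prop}
\label{prop:tight}
Every $K$-query with a tight split is hard.
\end{prop}

Let $Q$ be such a query. Among all instances and all their tight splits, choose
$M$ and $(X,Y)$ with the fewest mixed facts. Add to $K$ all constants of $M$
outside $X\cup Y$, and let $L$, $R$, and $C$ be the sets of left, right, and
mixed facts of $M$. The set $C$ is nonempty, since the dissociation differs
from $M$.

\subsection{Choosing a Background}

We use a shorthand for labeled graphs with full edges. A \emph{diagram} is a
bipartite graph in which every node carries a nonempty \emph{family} of labels.
It stands for its \emph{expansion}, the labeled graph that has a node
$(x,\lambda)$ with label $\lambda$ for each $\lambda$ in the family of $x$, and
a full edge between $(x,\lambda)$ and $(y,\rho)$ whenever $xy$ is an edge. A
labeled graph with full edges is a diagram with singleton families. A diagram
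\emph{maps to} another if there is a side-preserving graph homomorphism such
that each label of a node is included in some label of its image. This gives a
$K$-homomorphism between the expansions. We write $\langle\A,\B\rangle$ for the
diagram with one edge whose ends carry the families $\A$ and $\B$.

Let $D_0$ be the dissociation of $M$. It does not satisfy $Q$, and it is the
$K$-sum of the neutral facts, $\langle\{L\},\{\emptyset\}\rangle$, and
$\langle\{\emptyset\},\{R\}\rangle$. Consider all pairs $(\A,\B)$ of nonempty
families $\A\subseteq2^L$ and $\B\subseteq2^R$ that are closed under subsets.
List them in an order that extends componentwise inclusion, and add the
diagrams $\langle\A,\B\rangle$ to $D_0$ by $K$-sums, one at a time. In the end,
$M$ maps to the result. Fix the pair $(\A,\B)$ whose addition first makes $Q$
true, and let $D$ be the instance just before.

If $\A$ or $\B$ were $\{\emptyset\}$, then $\langle\A,\B\rangle$ would map to
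$D_0$ and could not make $Q$ true. We can thus fix nonempty maximal members
$\sigma\in\A$ and $\tau\in\B$. The labels in $\A^\circ=\A\setminus\{\sigma\}$
and $\B^\circ=\B\setminus\{\tau\}$ are called \emph{ordinary}. They include all
proper subsets of $\sigma$ and $\tau$. Call a labeled graph or diagram
\emph{positive} if it satisfies $Q^D$, and \emph{negative} otherwise. By
construction,
\begin{enumerate}
\item[(B1)] $\langle\A,\B\rangle$ is positive;
\item[(B2)] a diagram is negative if each of its connected components maps to
$\langle\A^\circ,\B\rangle$ or to $\langle\A,\B^\circ\rangle$, since these two
diagrams are summands of $D$.
\end{enumerate}
The minimality of $C$ allows us to disregard edges that are not full.

\begin{lem}
\label{lem:light}
Let $G$ be a labeled graph and $G'$ the result of deleting its non-full edges.
If $G'$ maps to a negative diagram without isolated nodes, then $G$ is negative.
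\end{lem}
\begin{proof}
Suppose that $G$ is positive. A non-full edge defines a split of $G\oplus_K D$
with fewer than $|C|$ mixed facts, and such a split is not tight. So we can
dissociate the non-full edges of $G$ one by one and stay positive. The result
is $G'$ with some bare leaves attached. It still maps to the negative diagram,
because every node of the latter has a neighbor. This is a contradiction.
\end{proof}

Next we show how to make most facts almost certain. Let $J$ be a labeled graph
with full edges in which some nodes are \emph{marked}. The facts of marked
nodes and of edges between marked nodes are \emph{fragile}. A random
\emph{outcome} $\omega$ keeps each fragile fact independently with probability
$p$. Let $J_\omega$ be obtained from $J$ by shrinking the labels of marked nodes
to the facts that are kept, and deleting every edge that has lost a fact. Fix a
number $c$. The outcome is \emph{good} if $J_\omega$ has a positive subgraph
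with at most $c$ nodes. It is \emph{bad} if $J_\omega$ maps to a negative
diagram without isolated nodes.

\begin{lem}
\label{lem:boost}
Given $J$ and a number $n$ in unary, one can compute in polynomial time, with
an oracle for $\PQE_P(Q)$, a number $q$ such that
\[
 \Pr(\omega\text{ is bad})\ \le\ q\ \le\ \Pr(\omega\text{ is not good})+2^{-n}.
\]
\end{lem}
\begin{proof}
Glue $N$ copies of $J$ together along the marked nodes and the edges between
them. Give every fact probability $p$, and let $q$ be the probability that the
world is negative. We can compute $q$ by Lemma~\ref{lem:background}. The
fragile facts occur only once, so each world determines an outcome $\omega$.
After deleting its non-full edges, the world maps to $J_\omega$. If $\omega$ is
bad, the world is therefore negative by Lemma~\ref{lem:light}. If $\omega$ is
good, fix a positive subgraph of $J_\omega$ with at most $c$ nodes. It has at
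most $c'$ non-fragile facts, for a constant $c'$. Each of the $N$ copies keeps
all of them with probability at least $p^{c'}$, independently of $\omega$ and
of the other copies. It suffices to choose $N=O(n)$ with
$(1-p^{c'})^N\le2^{-n}$.
\end{proof}

\subsection{Wires}

A node of a diagram is \emph{plain} if its family is $\A^\circ$ (on the left)
or $\B^\circ$ (on the right). A \emph{wire} is a diagram $E$ with only ordinary
labels and without isolated nodes, together with a plain left node $s$ and a
plain right node $t$, its \emph{ends}. We require that $s$ and $t$ are not
adjacent, or that $st$ is the only edge. Let $\widehat E$ be $E$ with $\sigma$
added to the family of $s$ and $\tau$ added to that of $t$. The wire is
\emph{live} if $\widehat E$ is positive. By (B1), the wire with a single edge
is live.

For odd $n$, let $E^n$ be the wire made of $n$ copies of $E$ in a zigzag. It has
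junction nodes $x_0,\dots,x_n$ and ends $x_0,x_n$. The $i$-th copy has ends
$x_{i-1}$ and $x_i$, of which the one with even index is its left end.

\begin{lem}
\label{lem:local}
If there is a live wire $E$ such that $E^3$ is not live, then $Q$ is hard.
\end{lem}
\begin{proof}
Let $G$ be a bipartite graph. Make its nodes plain, and replace each edge by a
copy of $E$ with the same ends. Add $\sigma$ to the families of the left nodes
of $G$ and $\tau$ to those of its right nodes. Let $J$ be the expansion, with
the nodes $(u,\sigma)$ and $(v,\tau)$ marked. In an outcome, call a node of $G$
\emph{on} if its marked node keeps its whole label. This happens with
probability $\alpha=p^{|\sigma|}$ on the left and $\beta=p^{|\tau|}$ on the
right. An edge $uv$ of $G$ \emph{fires} if $u$ and $v$ are on and, in case $E$
is a single edge, the edge between their marked nodes survives.

If some edge fires, then $J_\omega$ contains the expansion of $\widehat E$. So
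$\omega$ is good, taking for $c$ the number of nodes of that expansion. If no
edge fires, then $J_\omega$ maps to $\widehat{E^3}$, and $\omega$ is bad. To see
this when the ends of $E$ are not adjacent, send left nodes of $G$ to $x_0$ if
they are on and to $x_2$ otherwise, and send right nodes to $x_3$ if they are on
and to $x_1$ otherwise. No edge of $G$ is sent to $x_0x_3$, so each copy of $E$
can be sent to one of the three copies in $E^3$. When $E$ is a single edge, send
the nodes of $J_\omega$ with label $\sigma$ to $x_0$, those with label $\tau$ to
$x_3$, and all others to $x_2$ or $x_1$, according to their side.

Hence Lemma~\ref{lem:boost} approximates the probability that no edge fires.
This probability is a fraction with a known denominator of polynomial length,
so rounding gives its exact value. It is the partition function of $G$ for the
spins off and on, with
\[
 \mu=(1-\alpha,\alpha),\qquad \nu=(1-\beta,\beta),\qquad
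 H=\begin{pmatrix}1&1\\1&\theta\end{pmatrix},
\]
where $\theta=1-p^{|C|}$ if $E$ is a single edge, and $\theta=0$ otherwise.
Attaching a leaf to a node of $G$ realizes the field $(1,1-\beta+\beta\theta)$
on the left and $(1,1-\alpha+\alpha\theta)$ on the right. These fields are
positive and not constant, so both pairs of spins are exposed, and
Lemma~\ref{lem:spin} applies.
\end{proof}

In the remaining case, long wires stay live. We then count minimum cuts, using
a network of the kind considered by Provan and Ball \cite{PB}.

\begin{lem}
\label{lem:cuts}
If $E^3$ is live for every live wire $E$, then $Q$ is hard.
\end{lem}
\begin{proof}
We first construct a wire with a weak spot. Applying the assumption twice to
the single edge shows that the path $w_0,\dots,w_9$ of plain nodes is live. A
\emph{bridge} is a labeled graph obtained from the expansion of
$\langle\A^\circ,\B^\circ\rangle$ by shrinking node labels and deleting edges.
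Bridges are partially ordered by these two operations. For a set $\mathfrak B$
of bridges, obtain the wire $E(\mathfrak B)$ from the path by deleting $w_4$
and $w_5$ and inserting a private copy of each bridge in $\mathfrak B$. All left
nodes of a bridge are joined to $w_3$ and all its right nodes to $w_6$.

If $\mathfrak B$ contains only the least bridge, which has no edges, then
$E(\mathfrak B)$ is not live by (B2). If it contains the greatest bridge, then
$E(\mathfrak B)$ is live. Add the bridges one at a time, in an order that
extends the partial order. We find $\mathfrak B$ and a bridge $\Gamma$ such that
\begin{itemize}
\item $E(\mathfrak B)$ is not live, but $E:=E(\mathfrak B\cup\{\Gamma\})$ is;
\item $\Gamma$ has at least one fact, and all bridges strictly below $\Gamma$
are in $\mathfrak B$.
\end{itemize}
By assumption, $E^9=(E^3)^3$ is live. Folding the zigzag shows that
$\widehat{E^9}$ maps to $\widehat{E^5}$, so $E^5$ is live too.

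Let $G$ be a bipartite graph with $m\ge1$ edges and without isolated nodes. We
count its independent sets. Form a directed multigraph on the nodes of $G$ and
two new nodes $s,t$. For each edge $uv$ of $G$, with $u$ on the left, it has
three new arcs $s\to u\to v\to t$. The $3m$ arcs are thus partitioned into $m$
paths.

We turn this network into a diagram. Let $s$ be a left node with family $\A$
and $t$ a right node with family $\B$. Each node $x$ of $G$ becomes a plain
right node $x^{\mathrm{in}}$ and a plain left node $x^{\mathrm{out}}$, joined by
a copy of $E$. Put $s^{\mathrm{out}}=s$ and $t^{\mathrm{in}}=t$. Each arc
$x\to y$ becomes a copy of $E(\mathfrak B)$ with ends $x^{\mathrm{out}}$ and
$y^{\mathrm{in}}$, into which we insert $k$ copies of the bridge $\Gamma$, for a
$k$ chosen below. Let $J$ be the expansion, with the nodes of these inserted
copies marked. An arc \emph{fails} if each of its $k$ copies of $\Gamma$ loses a
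fact. Arcs fail independently with probability $\varepsilon=(1-\gamma)^k$, where
$\gamma\in(0,1)$ is the probability that a copy of $\Gamma$ keeps all its facts.

If there is a directed path from $s$ to $t$ on which no arc fails, then
$J_\omega$ contains the expansion of $\widehat{E^5}$. So $\omega$ is good, for a
suitable constant $c$. If there is no such path, at least $m$ arcs fail. Suppose
that exactly $m$ arcs fail, and let $S$ be the set of nodes reachable from $s$
along the other arcs. Each of the $m$ paths leaves $S$, and every arc that
leaves $S$ fails. Hence each path leaves $S$ exactly once, no arc enters $S$,
and the failing arcs are precisely those that leave $S$.

Call a set $S$ \emph{closed} if $s\in S$, $t\notin S$, and no arc enters $S$.
Exactly $m$ arcs leave a closed set, and they determine it. A set $S$ with
$s\in S$ and $t\notin S$ is closed iff the left nodes of $G$ outside $S$ and the
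right nodes of $G$ inside $S$ form an independent set. So the number of closed
sets is the number $i(G)$ of independent sets.

If the failing arcs are those that leave a closed set $S$, then $J_\omega$ maps
to $\widehat{E(\mathfrak B)}$, and $\omega$ is bad. Indeed, send everything that
comes from nodes and arcs inside $S$ to $w_0$ or $w_1$, according to its side.
Send everything that comes from nodes and arcs outside $S$ to $w_8$ or $w_9$. An
arc that leaves $S$ now has its ends at $w_0$ and $w_9$. Its copies of $\Gamma$
have all become bridges strictly below $\Gamma$, so the arc maps to
$E(\mathfrak B)$.

Let $\delta=\varepsilon^m(1-\varepsilon)^{2m}$. More than $m$ arcs fail with
probability at most $2^{3m}\varepsilon^{m+1}$. Lemma~\ref{lem:boost} thus yields
a number $q$ with
\[
 i(G)\,\delta\ \le\ q\ \le\ i(G)\,\delta+2^{3m}\varepsilon^{m+1}+2^{-n}.
\]
Choose $k=O(m)$ with $\varepsilon\le2^{-5m-2}$, and then $n=O(m^2)$ with
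$2^{-n}\le\delta/4$. Since $\delta\ge2^{-2m}\varepsilon^m$, both error terms are
at most $\delta/4$. Therefore $i(G)=\lfloor q/\delta\rfloor$.
\end{proof}

Lemmas~\ref{lem:local} and~\ref{lem:cuts} together prove
Proposition~\ref{prop:tight}.

\section{Bounded Queries}
\label{sec:bounded}

By Proposition~\ref{prop:tight} and Lemma~\ref{lem:bounded}, a $K$-query that is
not hard is bounded. We now give an algorithm for all such queries. The first
step corresponds to the use of inclusion--exclusion in \cite{DS}.

An instance is \emph{connected} if it is a single ground fact, or if it is
nonempty, has no ground facts, and any two of its facts are linked by a
sequence of facts in which neighbors share a free constant. A bounded $K$-query
is \emph{connected} if its patterns can be chosen connected. As
$K$-homomorphisms send free constants to free constants, a connected $Q$
satisfies
\begin{equation}
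\label{eq:mult}
 \chi_Q(\emptyset)=1\qquad\text{and}\qquad
 \chi_Q(I\oplus_K J)=\chi_Q(I)\,\chi_Q(J).
\end{equation}

\begin{lem}
\label{lem:factors}
For every bounded $K$-query $Q$, there are connected $K$-queries
$Q_1,\dots,Q_n$ and integers $c_1,\dots,c_n$ such that
$\chi_Q=\sum_i c_i\chi_{Q_i}$ and each $\PQE_P(Q_i)$ reduces to $\PQE_P(Q)$.
\end{lem}
\begin{proof}
Each pattern of $Q$ is a $K$-sum of connected instances $N$. So $\chi_Q$ is a
Boolean function of the indicators of $N\not\to_K I$, and hence a multilinear
integer polynomial in them. Every monomial is $\chi_{Q'}$ for a connected
$K$-query $Q'$. After collecting equal functions, we may assume that the
$\chi_{Q_i}$ are distinct and the $c_i$ are nonzero.

By \eqref{eq:mult}, the $\chi_{Q_i}$ are distinct homomorphisms from a monoid to
$(\mathbb Q,\cdot)$. They are thus linearly independent, by the Dedekind--Artin
lemma. Choose instances $D_1,\dots,D_n$ for which the matrix
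$(\chi_{Q_i}(D_j))$ is invertible. Then
\[
 Z_{Q^{D_j}}(I)=\sum_i c_i\,\chi_{Q_i}(D_j)\,Z_{Q_i}(I)\qquad(1\le j\le n).
\]
We obtain the left-hand sides from Lemma~\ref{lem:background} and solve for the
$Z_{Q_i}(I)$.
\end{proof}

The next lemma is the numerical test announced in the introduction.

\begin{lem}
\label{lem:indep}
Let $Q$ be a connected $K$-query that is not hard. Let $I$ be a TID without
ground facts and with probabilities in $P$, and let $f,g\in I$ with
$\fr(f)\cap\fr(g)=\emptyset$. Then
\begin{equation}
\label{eq:indep}
 Z_Q(I)\cdot Z_Q(I\setminus\{f,g\})=Z_Q(I\setminus\{f\})\cdot Z_Q(I\setminus\{g\}).
\end{equation}
If $|P|\ge2$, this holds for arbitrary probabilities.
\end{lem}
\begin{proof}
Let $X=\fr(f)$, let $Y$ consist of the other free constants of $I$, and let
$L,R,C$ be the sets of left, right, and mixed facts of $I$. Then $f\in L$ and
$g\in R$. We view labeled graphs as TIDs by giving each fact the probability of
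its original in $I$. The four TIDs in \eqref{eq:indep} are single full edges,
with left label $L$ or $L\setminus\{f\}$ and right label $R$ or
$R\setminus\{g\}$.

\smallskip\noindent
\emph{Step 1: a spin system.}
By Proposition~\ref{prop:tight}, $Q$ has no tight split. Hence dissociating all
edges of a labeled graph does not change $\chi_Q$. The result is a $K$-sum of
stars with bare leaves, one for each node, and by \eqref{eq:mult} the value of
$\chi_Q$ is the product of its values on these stars.

Let $O$ be the family of all $\kappa\subseteq C$ such that an edge with label
$\kappa$ and bare ends does not satisfy $Q$. A \emph{spin} is a subfamily of $O$
that contains $\emptyset$ and is closed under subsets. For $\lambda\subseteq L$
and a spin $a$, let $F(\lambda,a)$ be the value of $\chi_Q$ on the star whose
center is a left node with label $\lambda$ and which has one edge for each label
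in $a$. This function is decreasing in both arguments. By M\"obius inversion,
there are integers $\mu_\lambda(a)$ with
$F(\lambda,a)=\sum_{a'\supseteq a}\mu_\lambda(a')$. Every star with center label
$\lambda$, edge labels $\kappa_1,\dots,\kappa_d$, and bare leaves then has the
value
\[
 \sum_a\mu_\lambda(a)\prod_{i=1}^d[\kappa_i\in a].
\]
Indeed, both sides vanish if some $\kappa_i\notin O$. Otherwise, the star is
$K$-homomorphically equivalent to the one for the least spin that contains all
$\kappa_i$. Define $\nu_\rho(b)$ for $\rho\subseteq R$ in the same way.

Fix $L_0\in\{L,L\setminus\{f\}\}$ and $R_0\in\{R,R\setminus\{g\}\}$. Let $\mu$
and $\nu$ be the expectations of $\mu_\lambda$ and $\nu_\rho$ over random worlds
$\lambda\subseteq L_0$ and $\rho\subseteq R_0$. Let $H(a,b)$ be the probability
that a random world $\kappa\subseteq C$ lies in $a\cap b$. It is positive,
because $\emptyset\in a\cap b$ and no fact is certain. Let $\Sigma$ and
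$\Sigma'$ be the supports of $\mu$ and $\nu$. On graphs with full edges and node
labels $L_0$ and $R_0$, taking expectations shows that $Z_Q$ is the partition
function for $\mu,\nu,H$. Moreover, attaching a bare leaf by an edge with label
$C'\subseteq C$ realizes the positive field
\[
 \varphi_{C'}(a)=\Pr(\text{a random world }\kappa\subseteq C'\text{ lies in }a),
\]
on either side. The star of the leaf itself only requires $\kappa\in O$, which
follows from $\kappa\in a$. With these fields, we have a spin system whose
partition function reduces to $\PQE_P(Q)$.

\smallskip\noindent
\emph{Step 2: $H$ has rank at most one on $\Sigma\times\Sigma'$.}
We claim that the point of a spin $a$ is not a convex combination, with positive
coefficients, of the points of other spins $a_1,\dots,a_j$. Take a minimal $C'$
on whose membership $a,a_1,\dots,a_j$ do not all agree. On these spins,
$\varphi_{C'}$ takes exactly two values, according to whether $C'$ is a member.
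The value at $a$ is thus extreme, and some $a_i$ has the other value. This
proves the claim.

So the points of $\Sigma$ are distinct and all of them are vertices of their
convex hull. Consequently, every edge of this polytope is an exposed pair, and
likewise for $\Sigma'$. As $Q$ is not hard, Lemma~\ref{lem:spin} shows that the
$2\times2$ minor of $H$ vanishes for any two such edges. The graph of a polytope
is connected and $H$ is positive. For an edge $b,b'$, the ratio $H(a,b)/H(a,b')$
is therefore the same for all $a\in\Sigma$. Using connectedness once more, all
columns are proportional.

\smallskip\noindent
\emph{Step 3: comparing the four systems.}
Let $a_*$ be a maximal spin with $F(\emptyset,a_*)=1$. It exists because
$F(\emptyset,\{\emptyset\})=1$. For every $\lambda$, we have $F(\lambda,a)=0$ for
all $a\supsetneq a_*$, and thus $\mu_\lambda(a_*)=F(\lambda,a_*)\ge0$. For
$\lambda=\emptyset$, which has positive probability, this value is $1$. Hence
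$a_*\in\Sigma$ for both choices of $L_0$. Similarly, there is a spin $b_*$ that
lies in $\Sigma'$ for both choices of $R_0$. By Step~2,
$H(a,b)=H(a,b_*)H(a_*,b)/H(a_*,b_*)$ on $\Sigma\times\Sigma'$. The value of $Z_Q$
on the single edge with labels $L_0,R_0$ is therefore
\[
 \frac1{H(a_*,b_*)}\Bigl(\sum_a\mu(a)H(a,b_*)\Bigr)\Bigl(\sum_b\nu(b)H(a_*,b)\Bigr).
\]
This is a function of $L_0$ times a function of $R_0$, which gives
\eqref{eq:indep}.

\smallskip
For the last statement, we use a degree argument as in \cite{KS}. The difference
of the two sides of \eqref{eq:indep} is a polynomial in the probabilities, of
degree at most two in each. It vanishes whenever they lie in $P\cup\{0\}$, since
probability $0$ means deleting a fact. If this set has at least three elements,
the polynomial is zero.
\end{proof}

\begin{prop}
\label{prop:algo}
If a $K$-query $Q$ is not hard, then $\PQE_P(Q)$ is in $\FP$. If in addition
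$|P|\ge2$, then $\PQE(Q)$ is in $\FP$.
\end{prop}
\begin{proof}
We consider TIDs with probabilities in $P$ if $|P|=1$, and all TIDs otherwise.
By induction on $r$, for all $K$ and all $K$-queries $Q$ that are not hard, we
show that $Z_Q$ can be computed in polynomial time on TIDs whose facts have at
most $r$ free constants. For $r=0$, such TIDs have bounded size.

Let $r>0$. The query $Q$ is bounded, and by Lemma~\ref{lem:factors} we may
assume that it is connected. By \eqref{eq:mult}, the ground facts contribute a
separate factor, so assume that the input $I$ has none. If the facts of
probability $1$ already satisfy $Q$, which we can test using the patterns, then
$Z_Q(I)=0$. Otherwise $Z_Q$ is positive on all subsets of $I$.

Pick $f\in I$, and let $N$ be the set of facts of $I$ that share a free constant
with $f$. By Lemma~\ref{lem:indep}, deleting a fact outside $N$ does not change
the ratio $Z_Q(I)/Z_Q(I\setminus\{f\})$. Deleting all of them in turn gives
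\[
 Z_Q(I)=Z_Q(I\setminus\{f\})\cdot\frac{Z_Q(N)}{Z_Q(N\setminus\{f\})}.
\]
Every fact of $N$ has at most $r-1$ constants outside $K'=K\cup\fr(f)$. Up to
renaming, there are at most $r$ possibilities for $K'$, and $Q$ is a $K'$-query
that is not hard. The induction hypothesis thus lets us compute the fraction. We
continue with $I\setminus\{f\}$ until no facts remain. This takes $2|I|$ calls
to the algorithms for $r-1$, and all numbers involved have polynomial length.
\end{proof}

\section{The Dichotomy}
\label{sec:dicho}

Propositions~\ref{prop:tight} and~\ref{prop:algo}, together with
Lemma~\ref{lem:hier}, give our main result.

\begin{thm}
\label{thm:main}
Let $Q$ be a homomorphism-closed query over a schema of any arity, and let $P$
be a nonempty set of rationals in $(0,1)$.
\begin{enumerate}
\item $\PQE_P(Q)$ is in $\FP$ or $\sP$-hard. In particular, this holds for
counting the subinstances that satisfy $Q$.
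\item $\PQE_P(Q)$ is $\sP$-hard unless $Q$ is equivalent to a finite union of
hierarchical CQs. In particular, it is $\sP$-hard if $Q$ is not FO-rewritable.
\item If $|P|\ge2$, then $\PQE_P(Q)$ is $\sP$-hard or $\PQE(Q)$ is in $\FP$.
\end{enumerate}
\end{thm}

Points~1 and~3 were proved for all $K$-queries. They thus extend to non-Boolean
queries, by taking the constants of the candidate answer as $K$.

Dalvi and Suciu \cite{DS} define a decidable class of safe UCQs and prove that
$\PQE(Q)$ is in $\FP$ if the UCQ $Q$ is safe and $\sP$-hard otherwise. This
identifies the tractable case in Point~3.

\begin{cor}
\label{cor:safe}
Let $Q$ be homomorphism-closed. If $Q$ is equivalent to a safe UCQ, then
$\PQE(Q)$ is in $\FP$. Otherwise $\PQE(Q)$ is $\sP$-hard, and so is $\PQE_P(Q)$
for every set $P$ of at least two rationals in $(0,1)$.
\end{cor}
\begin{proof}
By Point~2 and \cite{DS}, it remains to prove the last statement for an unsafe
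UCQ. If $\PQE_P(Q)$ were not $\sP$-hard, then Point~3 would put the $\sP$-hard
problem $\PQE(Q)$ into $\FP$. But then every problem is $\sP$-hard under Turing
reductions.
\end{proof}

The corollary fails for a single probability, unless $\sP\subseteq\FP$. Let
$Q^*$ be the union of the four Boolean CQs
\[
\begin{array}{l@{\qquad}l}
 \mn R(x)\wedge\mn A_1(x,y)\wedge\mn A_2(x,y), &
 \mn S(x,y)\wedge\mn A_1(x,y)\wedge\mn B_2(x,y),\\[1mm]
 \mn T(y)\wedge\mn B_1(x,y)\wedge\mn B_2(x,y), &
 \mn S(x,y)\wedge\mn A_2(x,y)\wedge\mn B_1(x,y).
\end{array}
\]

\begin{prop}
\label{prop:example}
$\PQE_{\{1/2\}}(Q^*)$ is in $\FP$, while $\PQE_{\{1/3,1/2\}}(Q^*)$ is
$\sP$-hard.
\end{prop}
\begin{proof}
Fix an ordered pair $(a,b)$ of constants, possibly equal. Let $i,j\in\{0,1\}$
say whether $\mn R(a)$ and $\mn T(b)$ are in the world. Let $n_{ij}$ be the
number of subsets of the binary input facts on $(a,b)$ that yield no match with
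$(x,y)=(a,b)$. If all five binary facts are in the input, we distinguish whether
$\mn S(a,b)$ is absent from the subset or present, and find
\[
 (n_{ij})=\begin{pmatrix}16&12\\12&9\end{pmatrix}
 +\begin{pmatrix}9&8\\8&7\end{pmatrix}
 =\begin{pmatrix}25&20\\20&16\end{pmatrix}.
\]
This matrix has rank one. If only the $\mn S$-fact is missing from the input,
we get the first summand, which has rank one. If an $\mn A$-fact is missing,
$n_{ij}$ does not depend on $i$, and if a $\mn B$-fact is missing, it does not
depend on $j$. In every case, $n_{ij}$ is a rational function of $i$ times a
rational function of $j$.

The number of subinstances that falsify $Q^*$ is the sum, over all choices of
the unary facts, of the product of the $n_{ij}$ over all pairs. By the above,
this sum factors into one term for each constant in the role of $x$ and one for
each constant in the role of $y$. It can thus be computed in polynomial time.

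Now take the seven facts for a pair with $a\ne b$. Give $\mn S(a,b)$ probability
$1/3$ and the others probability $1/2$. Conditioned on $i$ and $j$, the query is
false with probability $z_{ij}$, where
\[
 48\,(z_{ij})=2\begin{pmatrix}16&12\\12&9\end{pmatrix}
 +\begin{pmatrix}9&8\\8&7\end{pmatrix}
 =\begin{pmatrix}41&32\\32&25\end{pmatrix}.
\]
For $f=\mn R(a)$ and $g=\mn T(b)$, the two sides of \eqref{eq:indep} differ by
$(z_{00}z_{11}-z_{01}z_{10})/4$. This is nonzero, as $41\cdot25\neq32\cdot32$.
Since $Q^*$ is connected, it is hard for $P=\{1/3,1/2\}$ by
Lemma~\ref{lem:indep}.
\end{proof}

\section{Ontology-Mediated Queries}
\label{sect:omqs}\label{sec:omq}

A Boolean OMQ $(\mathcal T,\mathbf S,q)$ consists of an ontology $\mathcal T$, a
data schema $\mathbf S$, and a Boolean UCQ $q$. It is true on an
$\mathbf S$-instance $I$ if every model of $I$ and $\mathcal T$ satisfies $q$.
Suppose that $\mathcal T$ is an FO theory without equality, and that neither
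$\mathcal T$ nor $q$ contains constants or function symbols. Then the OMQ is
homomorphism-closed. To see this, let $h$ be a homomorphism from $I$ to $J$, and
take a model of $J$ and $\mathcal T$ that falsifies $q$. Add each constant $a$
of $I$ as a new duplicate of $h(a)$. The result is a model of $I$, and
duplicating elements does not affect sentences without equality.

This setting includes description logics up to $\mathcal{SHI}$, with no
restriction on transitive roles in $q$. It also includes the guarded fragment
without equality, disjunctive existential rules, and disjunctive Datalog, and
hence the complements of MMSNP sentences \cite{BCLW}.

\begin{thm}
For every such OMQ $Q$, both $\PQE(Q)$ and subinstance counting are in $\FP$ or
$\sP$-hard, and both are $\sP$-hard if $Q$ is not FO-rewritable. It is decidable
which case of Corollary~\ref{cor:safe} applies when $Q$ is a Boolean MDDLog
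program, the complement of an MMSNP sentence, or a Boolean OMQ with an
$\mathcal{SHI}$ ontology whose UCQ uses no role with a transitive subrole.
\end{thm}
\begin{proof}
The first part follows from Theorem~\ref{thm:main} and
Corollary~\ref{cor:safe}. The queries in the second part can be translated
effectively into Boolean MDDLog. There, one can decide FO-rewritability and
compute a UCQ-rewriting when it exists \cite{FKL}. It remains to test this UCQ
for safety \cite{DS}.
\end{proof}

\section{Discussion}
\label{sec:disc}

Over uncertain data, FO-rewritability is necessary for tractability, whatever
the arity of the schema and the expressive power of the homomorphism-closed
language, and even if all facts have the same probability. Among the rewritable
queries, the tractable ones are the safe UCQs once two probabilities in $(0,1)$
are available. With a single probability there is still a dichotomy, but there
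are further tractable queries.

For a single probability, our proof describes tractability by the absence of
tight splits and by the identities \eqref{eq:indep}, for the queries reached by
the recursion in Proposition~\ref{prop:algo}. These conditions range over all
instances, and we do not know whether they can be decided for a given UCQ. It
would also be interesting to know how the set of probabilities $p$ for which an
unsafe UCQ is tractable can look. By Corollary~\ref{cor:safe} it cannot be
exploited for two values of $p$ at once, and Proposition~\ref{prop:example}
shows that it can be nonempty. Finally, our results concern exact computation,
and they leave the approximability of non-rewritable queries open.

\end{document}
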